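\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}

\begin{document}
\title[Congruent elliptic curves with integral $j$-invariant]
{On congruent elliptic curves with integral $j$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Frey--Mazur conjecture, with an effective absolute
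constant, for elliptic curves over $\Q$ with integral $j$-invariant and
a given sign of $c_6$. In particular, for large $n$ there are no
triples of $n$-congruent, pairwise geometrically non-isogenous elliptic
curves over $\Q$ with everywhere potentially good reduction.
\end{abstract}

\maketitle

\section*{Introduction}

An {\em $n$-congruence} between elliptic curves $E$ and $E'$ over a
field $K$ is a Galois equivariant isomorphism $\phi:E[n]\to E'[n]$. Any
isogeny of degree prime to $n$ gives one. For small $n$ there are many
others: for instance Fisher \cite{F9} finds infinitely many pairs, and
also some triples, of non-isogenous $9$-congruent curves over $\Q$. The
Frey--Mazur conjecture, which grew out of a question in \cite{M} (see
\cite{Frey}, \cite{D}), predicts that there is an absolute constant
such that, for every larger prime $p$, any two $p$-congruent elliptic
curves over $\Q$ are isogenous. For numerical evidence see \cite{CF}.

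The analogue over complex function fields is a theorem of Bakker and
Tsimerman \cite{BT}, and Sajadi \cite{Sa} treats semistable curves over
function fields of any characteristic. Over number fields, Masser and
W\"ustholz \cite{MW} bound $p$ in terms of the larger of the heights of
$E$ and $E'$, and Studnia \cite{St} determines the curves that are
$23$-congruent to $y^2=x^3-23$. Proofs of the Vojta and Bombieri--Lang
conjectures have recently been announced, and Turcas \cite{T} has
deduced Serre's uniformity conjecture from the latter. We make no use
of these announcements, for which see \cite[Section 1.4]{T}.

In this paper we obtain a bound that depends on neither curve, when the
$j$-invariants are integers and the invariants $c_6$ have the same
sign. More generally it is enough that a fixed proportion of the height
of each curve comes from the real place. We assume nothing about the
conductors, the Szpiro ratios or the relative size of the two heights.
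We do not prove the conjecture in full.

The proof has two parts. The period theorem of Gaudron and R\'emond
\cite{GR} shows that one height must exceed the other by a factor of
order $n^2$. The Thue--Siegel method on $X(n)\times X(n)$ shows that so
large a gap is impossible. The two ranges meet only because we evaluate
the auxiliary function at many Hecke translates of our point, which
gains a power of $\log n$.

Several ingredients have well known antecedents. Quotients by the graph
of a map on torsion points are used in \cite{MW}, and Bilu and Parent
\cite{BP} play isogeny estimates against bounds for integral points on
modular curves. The effective Thue--Siegel principle, and its
strengthening by a group action, are due to Bombieri \cite{B1},
\cite{B2}. Auxiliary modular forms are evaluated at isogenous points in
\cite{BDGP}. Our zero estimate is a variant of Dyson's lemma for a
product of curves; compare \cite{Vi}, \cite{Vo}.

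Throughout, $K$ is a number field of degree $d$, and $h(\alpha)$ is the
absolute logarithmic Weil height of an algebraic number $\alpha$.
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ are effective and
depend at most on $d$.

\section{Statement of results}

The sign of the invariant $c_6(E)$ of an elliptic curve over $\R$ does
not depend on the Weierstrass equation.

\begin{Theorem}\label{thm:Q}
There is an effective absolute constant $n_0$ with the following
property. Let $E$ and $E'$ be elliptic curves over $\Q$ with
$j(E),j(E')\in\Z$ and $c_6(E)c_6(E')\ge0$. Suppose that they are
$n$-congruent for some $n>n_0$. Then
\begin{enumerate}
\item[(i)] $E$ and $E'$ are isogenous over $\Qbar$;
\item[(ii)] if $n$ is prime, they are isogenous over $\Q$.
\end{enumerate}
\end{Theorem}

This follows from an inequality with no integrality hypothesis. For
$K\subset\R$ and $E/K$ an elliptic curve, we put
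\[ h(E)=1+h(j(E)),\qquad \lambda(E)=1+\log\max(1,|j(E)|). \]
Thus $\lambda(E)\le d\,h(E)$, with equality if $K=\Q$ and $j(E)\in\Z$.

\begin{Theorem}\label{thm:ineq}
Let $K\subset\R$ and let $n>1$ be a prime power. Let $E$ and $E'$ be
$n$-congruent elliptic curves over $K$ that are not isogenous over
$\Kbar$. If $c_6(E)c_6(E')\ge0$ then
\[ \frac{\lambda(E)}{h(E)}\cdot\frac{\lambda(E')}{h(E')}
   \ll(\log n)^{-1/3}. \]
\end{Theorem}

The condition on signs can be dropped at the cost of a factor of two.

\begin{Corollary}\label{cor}
There is an effective constant $n_0(d)$ such that, if $K$ is totally
real and $n>n_0(d)$, then any set of mutually $n$-congruent elliptic
curves over $K$ with integral $j$-invariants meets at most $2d$ isogeny
classes over $\Kbar$.
\end{Corollary}
\begin{proof}
For each curve choose an embedding $K\subset\R$ with
$\lambda(E)\ge h(E)$, and a sign with $\pm c_6(E)\ge0$. There are $2d$
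possible choices. A large integer has a large prime power factor, so by
Theorem~\ref{thm:ineq} two curves with the same choice are isogenous
over $\Kbar$.
\end{proof}

In the notation of \cite{F9}, the case $K=\Q$ says that for large $n$,
and for every $E/\Q$, the rational points of $X_E(n)$ and $X_E^-(n)$
with integral $j$-invariant account for at most two geometric isogeny
classes.

\section{Real periods and a gap principle}\label{sec:gap}

Let $E/\R$ have period lattice $\Lambda$ with respect to a real
Weierstrass equation. Let $\omega^+$ and $\omega^-$ generate
$\Lambda\cap\R$ and $\Lambda\cap i\R$, and put
$\rho(E)=|\omega^-/\omega^+|$. Let $\omega$ be the shorter of
$\omega^\pm$, and $r=\max(\rho(E),\rho(E)^{-1})$. Then
$\Lambda=\omega(\Z+\Z\tau)$ with $\tau=ir$ or $(1+ir)/2$, and
$c_6=(2\pi/\omega)^6E_6(\tau)$. The Eisenstein series $E_6$ is real on
these two half-lines, tends to $1$ as $r\to\infty$, and vanishes only
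at $r=1$. Hence $c_6(E)$ has the sign of $\rho(E)-1$. So $\omega$ is
real if $c_6>0$, is imaginary if $c_6<0$, and may be taken to be either
if $c_6=0$. Moreover $y=\im\tau$ satisfies
\[ y\ge\tfrac12,\qquad y\asymp\lambda(E). \]

Until the end of the proof of Theorem~\ref{thm:ineq} we let $E$, $E'$
and $n$ be as in that theorem, with $\phi:E[n]\to E'[n]$ the
congruence. We may assume that $n$ is larger than any given constant.
We write
\[ h=h(E),\qquad h'=h(E'),\qquad L=\log n, \]
and assume that $h\le h'$. By hypothesis we may take $\omega$ and
$\omega'$ to be both real or both imaginary. Dividing by them we
identify
\[ E(\C)=\C/(\Z+\Z\tau),\qquad E'(\C)=\C/(\Z+\Z\tau'), \]
and we put $y=\im\tau$, $y'=\im\tau'$. Since $\phi$ is defined over
$K$, it gives a map on complex points that does not depend on an
embedding of $\Kbar$ in $\C$ over $K$.

\begin{Lemma}\label{lem:par}
After halving $n$ if it is even, and multiplying $\phi$ by a unit, we
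may assume that $\phi(1/n)=1/n$.
\end{Lemma}
\begin{proof}
Complex conjugation acts on both curves by $z\mapsto\bar z$, or on both
by $z\mapsto-\bar z$. So $\phi$ commutes with $z\mapsto z+\bar z$. The
image of the $n$-torsion under this map lies between
$\langle2/n\rangle$ and $\langle1/n\rangle$. Hence $\phi(2/n)$ lies in
$\langle1/n\rangle$. It has the same order as $2/n$, and so generates
$\langle 2/n\rangle$.
\end{proof}

We write $h_F$ for the stable Faltings height. It is additive on
products, and an isogeny of degree $m$ increases it by at most
$\frac12\log m$ \cite{Fa}. For an elliptic curve,
$\max(1,h_F)\asymp1+h(j)$ \cite{Si}. We need the following case of
\cite[Th\'eor\`eme 1.3]{GR}.

\begin{Theorem}[Gaudron, R\'emond]\label{thm:GR}
Let $(A,\LL)$ be a polarised abelian variety of dimension $g$ over
$K\subset\C$. Let $\varpi$ be a period of $A$ that is not tangent to any
proper abelian subvariety of $A_\C$, and let $\|\varpi\|$ be its norm
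for the Riemann form of $\LL$. Then
\[ (\deg_\LL A)^{1/g}\le195g^{2g+9}\,d\,\|\varpi\|^2
   \max\big(1,h_F(A),\log(d\|\varpi\|^2)\big). \]
\end{Theorem}

\begin{Proposition}\label{prop:gap}
We have $n\sqrt{yy'}\ll h'$. In particular $L\ll h'$.
\end{Proposition}
\begin{proof}
Let $\pi:E\times E'\to A$ be the quotient by the graph of $\phi$, and
let $\nu:A\to E\times E'$ satisfy $\nu\pi=[n]$. Both isogenies have
degree $n^2$. Let $\LL$ be the pull back by $\nu$ of the product of the
polarisations of degrees $\lceil y\rceil$ and $\lceil y'\rceil$. Then
$\deg_\LL A\ge2n^2yy'$.

Identify the tangent space of $A$ with $\C^2$ using $\pi$. By
Lemma~\ref{lem:par}, $\varpi=(1/n,1/n)$ is a period of $A$. Its image
under $\nu$ is $(1,1)$, and so
\[ \|\varpi\|^2=\lceil y\rceil/y+\lceil y'\rceil/y'\le4. \]
As $E$ and $E'$ are not geometrically isogenous, their images are the
only elliptic curves in $A_\C$ through the origin, and $\varpi$ is
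tangent to neither. Theorem~\ref{thm:GR} gives $n\sqrt{yy'}\ll h'+L$.
Since $yy'\ge1/4$ and $n$ is large, the term $L$ may be dropped.
\end{proof}

\section{Functions on $X(n)$}\label{sec:X}

Fix a primitive $n$th root of unity $\zeta$. Let $X/\Q(\zeta)$ be the
compactified moduli space of elliptic curves $E_1$ with an isomorphism
$\alpha:(\Z/n\Z)^2\to E_1[n]$, where the Weil pairing of the images of
the standard basis vectors is a prescribed primitive $n$th root of
unity. Since $n$ is a prime power, the degree
$N=\frac12\#\SL_2(\Z/n\Z)$ of $j$ and the genus $g$ of $X$ satisfy
\[ \tfrac38n^3\le N\le\tfrac12n^3,\qquad 2g-2\le N. \]

There are $N/n$ cusps $c_v=c_{-v}$, indexed by the vectors
$v\in(\Z/n\Z)^2$ of order $n$. The cusp $c_v$, and the $q$-expansion
there, come from a level structure on the Tate curve over
$\Q(\zeta)((q^{1/n}))$ that sends $v$ to $\zeta\in\mu_n$. Suppose that
$\Q(\zeta)$ is embedded in $\C$ with $\zeta\mapsto e^{2\pi ir/n}$. If
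$(\C/(\Z+\Z\tau_1),\alpha)$ is a point of $X(\C)$ with $\alpha(v)=r/n$,
then functions are evaluated at this point by taking $q^{1/n}$, in
their expansions at $c_v$, to be a suitable $n$th root of
$e^{2\pi i\tau_1}$. We say that such a point has {\em depth $\im\tau_1$
at $c_v$}.

For $e\ge0$ an integer, let $R_e$ be the set of $u\in\Q(\zeta)(X)$ that
are regular away from the cusps, and whose $q$-expansions all lie in
$q^{-e}\Z[\zeta][[q^{1/n}]]$. The Fricke functions generate
$\Q(\zeta)(X)$ over $\Q(\zeta)(j)$, and their $q$-expansions have
bounded denominators \cite[Chapter 6]{L}. So for $e$ large enough,
$R_e$ contains a basis for this field extension.

If $u\in R_e$ then the $k$th elementary symmetric function of the
conjugates of $u$ under $\SL_2(\Z/n\Z)/\{\pm1\}$ is a polynomial in $j$
of degree at most $ke$, with coefficients in $\Z[\zeta]$. Therefore at
any non-cuspidal point
\begin{equation}\label{eq:size}
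 |u|\le c\max(1,|j|)^e,
\end{equation}
where $c=1$ if the absolute value is non-archimedean, and $c$ depends
only on $u$ if it is archimedean. For $i\ge0$ we define
\[ \partial_i=\frac{\big(n^2j(j-1728)\big)^i}{i!}\,\frac{d^i}{dj^i}. \]

\begin{Lemma}\label{lem:der}
We have $\partial_iR_e\subset R_{e+i}$.
\end{Lemma}
\begin{proof}
The vector field $j(j-1728)\,d/dj$ is regular away from the cusps, and
$\partial_i$ is a polynomial in it with coefficients in $\Q[j]$. So if
$u\in R_e$ then $\partial_iu$ is regular away from the cusps. Since
$d/dj$ raises the order in $q$ by at least one, $\partial_iu$ has order
at least $-e-i$.

It remains to check integrality. We have
$q\in j^{-1}+j^{-2}\Z[[j^{-1}]]$. Replacing $j$ by $j+n^2z$ therefore
multiplies $q$ by $1+n^2f$ for some $f\in z\Z[[q,z]]$. It multiplies
$q^{1/n}$ by $(1+n^2f)^{1/n}$, which is a unit in $\Z[[q,z]]$ because
$n^{2k}\binom{1/n}{k}\in\Z$ for all $k$. So the Taylor series
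$\sum_i(n^2z)^i(d^iu/dj^i)/i!$ has coefficients in
$\Z[\zeta]((q^{1/n}))$.
\end{proof}

\section{A zero estimate}

In this section $X$ and $X'$ are any smooth projective curves over an
algebraically closed field of characteristic $0$, and $N$, $D$, $D'$
are positive integers with $2g(X)-2\le N$. For a divisor $Z$ on
$X\times X'$ we put
\[ \gamma(Z)=Z\cdot(X\times\mathrm{pt}),\qquad
   \gamma'(Z)=Z\cdot(\mathrm{pt}\times X'). \]
The Hodge index theorem gives $Z^2\le2\gamma(Z)\gamma'(Z)$.

Let $z$ and $z'$ be local co-ordinates on the two factors at a point
$x$. The {\em index} of $f=\sum f_{i,i'}z^iz'^{i'}$ is
\[ t_x(f)=\min\{i/D+i'/D':f_{i,i'}\ne0\}. \]
It is additive on products, and independent of the choice of $z$ and
$z'$. The index of an effective divisor is that of a local equation.
We have
\begin{equation}\label{eq:local}
 \dim\mathcal O_x/(f_1,f_2)\ge DD'\,t_x(f_1)\,t_x(f_2).
\end{equation}
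Indeed the substitution $(z,z')\leftarrow(z^{D'},z'^{D})$ multiplies
the left hand side by $DD'$, and turns $f_k$ into a series of
multiplicity $DD't_x(f_k)$.

Let $\Sigma\subset X\times X'$ be a finite set, with positive weights
$w(x)$. We put
\[ W_1=\sum w(x),\qquad W_2=\sum w(x)^2,\qquad W_\infty=\max w(x). \]
Let $U$ be the largest total weight on a fibre of either projection.
Let $V$ be the sum, over the fibres $\{P\}\times X'$ that meet
$\Sigma$, of the largest weight of a point on that fibre.

\begin{Proposition}\label{prop:zero}
If $Z$ is effective, $\gamma(Z)\le ND$ and $\gamma'(Z)\le ND'$, then
\[ \sum_{x\in\Sigma}w(x)t_x(Z)\ll
   NU+W_1+N\sqrt{W_2}+\frac{ND'}{D}(V+NW_\infty). \]
\end{Proposition}
\begin{proof}
Write $Z=\sum\mu_CC=Z_0+Z_1+Z_2$, where $Z_0$ consists of the fibres of
the two projections, $Z_1$ of the other components with $\mu_C\le D$,
and $Z_2$ of the rest. Counted with multiplicity, $Z_0$ has at most
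$ND$ fibres of index $1/D$ and at most $ND'$ fibres of index $1/D'$. So
it contributes at most $2NU$.

Let $C$ be an irreducible curve that is not a fibre, with local
equation $f$. The forms $(\partial f/\partial z)\,dz$ patch to give a
section of $\mathcal O(C)\otimes\mathrm{pr}_1^*\Omega_X$ restricted to
$C$. This section is non-zero, since the characteristic is $0$. Putting
$p_x(C)=\dim\mathcal O_x/(f,\partial f/\partial z)$, we therefore have
\begin{equation}\label{eq:polar}
 \sum_xp_x(C)\le C^2+N\gamma'(C).
\end{equation}

Let $T_x=t_x(Z_1)$. Using \eqref{eq:local}, the inequality
$t_x(\partial f/\partial z)\ge t_x(f)-1/D$, and $\mu_C\le D$, we find
\[ \sum_{C_1\ne C_2}\mu_{C_1}\mu_{C_2}(C_1\cdot C_2)_x
   +\sum_C\mu_C^2\,p_x(C)\ge DD'(T_x^2-T_x), \]
where the sums are over the components of $Z_1$. The left hand side is
non-negative. By \eqref{eq:polar} its sum over all $x$ is at most
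$Z_1^2+ND\gamma'(Z_1)\le3N^2DD'$. Hence $\sum_{T_x\ge2}T_x^2\le6N^2$.
By Cauchy--Schwarz, $Z_1$ contributes at most $2W_1+N\sqrt{6W_2}$.

Finally let $C$ be a component of $Z_2$. Then $\gamma(C)\le N$, and so
$\sum_xp_x(C)\le3N\gamma'(C)$. If $x\in C$ and $f(z,0)$ vanishes to
order $r$, then $t_x(C)\le r/D$ and $p_x(C)\ge r-1$. Thus
$t_x(C)\le(1+p_x(C))/D$. Since $C$ meets each fibre $\{P\}\times X'$ in
at most $\gamma'(C)$ points,
\[ \sum_{x\in\Sigma}w(x)t_x(C)\le\frac{\gamma'(C)}{D}(V+3NW_\infty). \]
We multiply by $\mu_C$ and sum over $C$.
\end{proof}

\section{Hecke translates}

We return to the congruence $\phi$, which raises the Weil pairing to
some power $\epsilon\in(\Z/n\Z)^\times$. Let $X$ and $X'$ be the curves
of Section~\ref{sec:X} for which the prescribed values of the pairing
are $\zeta$ and $\zeta^\epsilon$. We write $j'$, $q'$, $c'_v$, $R'_e$
and $\partial'_i$ for the objects attached to $X'$. The cusps of both
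curves are labelled using the same root of unity $\zeta$.

Let $\MM$ be the set of square-free integers $1\le m\le n$ that are
prime to $n$. Let $\delta(m)$ be the number of divisors of $m$, and
$\psi(m)=\prod_{\ell\mid m}(\ell+1)$.

\begin{Lemma}\label{lem:sums}
With $m$ running over $\MM$ we have
\[ \sum\delta(m)\psi(m)\ll n^2L,\quad
   \sum\delta(m)\psi(m)^2\ll n^3L,\quad
   \sum\delta(m)^2\psi(m)^2\ll n^3L^3. \]
Moreover
\[ \sum_{ab\in\MM,\ a\ge4b}\delta(ab)\,ab\gg n^2L^3. \]
\end{Lemma}
\begin{proof}
Let $f$ be a non-negative multiplicative function, supported on the
square-free integers and bounded on the primes. Then
$\sum_{m\le n}f(m)\ll nL^{-1}\prod_{\ell\le n}(1+f(\ell)/\ell)$ by
\cite[Theorem 01]{HT}. The upper bounds follow on taking
$f(\ell)=2^k(1+1/\ell)^2$ for $k=1,2$.

The sum of $\delta(m)^2$ over all square-free $m\le x$ is
$\asymp x(\log x)^3$. The terms divisible by the prime dividing $n$
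contribute at most four times as much as the others. Discarding the
terms with $m\le cn$, for a small absolute constant $c$, we obtain
\[ \sum_{ab\in\MM}\delta(ab)\,ab=\sum_{m\in\MM}\delta(m)^2m\gg n^2L^3. \]
The pairs with $1/4<a/b<4$ contribute at most
$n(\sum_{a\le2\sqrt n}\delta(a))^2\ll n^2L^2$. Since $n$ is large, the
last assertion follows by symmetry.
\end{proof}

For $m\in\MM$ let $\Sigma_m\subset(X\times X')(\Kbar)$ be the set of
points
\[ \big((E/G,\ \pi\alpha),\ (E'/G',\ \pi'\phi\alpha)\big). \]
Here $G\subset E$ and $G'\subset E'$ are any subgroups of order $m$,
with quotient maps $\pi$ and $\pi'$, and $\alpha$ is any level $n$
structure on $E$ whose Weil pairing has $m$th power $\zeta$. There are
$\psi(m)$ choices for each subgroup, and $N$ choices for $\pm\alpha$.
Let $\Sigma$ be the set of points in $\bigcup\Sigma_m$ at which neither
$j$ nor $j'$ equals $0$ or $1728$. For $x\in\Sigma$ we put
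\[ w(x)=\max\{\delta(m):x\in\Sigma_m\}. \]

Let $H=h+L$. By the properties of $h_F$ recalled in
Section~\ref{sec:gap}, and since $L\ll h'$, every $x\in\Sigma$
satisfies
\begin{equation}\label{eq:heights}
 h(j(x))\ll H,\qquad h(j'(x))\ll h'.
\end{equation}
Lemma~\ref{lem:sums} gives
\begin{equation}\label{eq:weights}
\begin{gathered}
 W_1\ll Nn^3L,\qquad W_2\ll Nn^3L^3,\qquad W_\infty\le n,\\
 V\ll Nn^2L,\qquad U\ll n^3L.
\end{gathered}
\end{equation}
For the last bound we note that, once $G$ and $G'$ are given, either
co-ordinate of a point of $\Sigma$ determines $\pm\alpha$.

The next lemma says that many of these points lie near the $N/n$ pairs
of cusps $(c_v,c'_v)$, out of the $(N/n)^2$ pairs in all.

\begin{Lemma}\label{lem:near}
Let $\sigma:\Kbar\to\C$ be an embedding over $K$. There is a subset
$\Sigma_\sigma\subset\Sigma$, and a function
$\kappa:\Sigma_\sigma\to[4,\infty)$, such that
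\begin{enumerate}
\item[(i)] for each $x\in\Sigma_\sigma$ there is a vector $v$ for which
the co-ordinates of $\sigma(x)$ have depth $\kappa(x)y$ at $c_v$ and
depth $\kappa(x)y'$ at $c'_v$;
\item[(ii)] $\sum_{x\in\Sigma_\sigma}w(x)\kappa(x)\gg Nn^2L^3$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We view $\Kbar$ as a subfield of $\C$ via $\sigma$, and write
$\zeta=e^{2\pi ir/n}$. Let $m=ab\in\MM$ with $a\ge4b$, and let
$0\le k,k'<b$ be integers. Put
\[ \tau_1=(a\tau+k)/b,\qquad\tau_1'=(a\tau'+k')/b. \]
Multiplication by $a$ defines isogenies $\pi:E\to\C/(\Z+\Z\tau_1)$ and
$\pi':E'\to\C/(\Z+\Z\tau'_1)$ of degree $m$. Each choice of $\pm\alpha$
then gives a point of $\Sigma_m$. Let $v$ be the vector with
$a\,\alpha(v)=r/n$. By Lemma~\ref{lem:par}, both $\pi\alpha$ and
$\pi'\phi\alpha$ send $v$ to $r/n$. So (i) holds with $\kappa=a/b$.

Since $\im\tau_1$ and $\im\tau_1'$ are at least $2$, these points
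belong to $\Sigma$. For the same reason their $j$-invariants determine
$\tau_1$ and $\tau_1'$ modulo $\Z$. They therefore determine the
coprime integers $a$ and $b$, and then $k$ and $k'$. So the points are
distinct, and there are $Nb^2$ of them for each pair $(a,b)$. The sum
in (ii) is at least $N\sum\delta(ab)\,b^2(a/b)$, and we apply
Lemma~\ref{lem:sums}.
\end{proof}

\section{Completion of proofs}

Let $S$ be a large parameter, and put
\[ D=\lfloor S/H\rfloor,\qquad D'=\lfloor S/h'\rfloor,\qquad
   \beta=\sqrt{\frac{yy'}{Hh'}},\qquad\Theta=\frac{\beta nS}{10}. \]
We have $\beta\ll1$ and $(D+D')L\ll S$. The estimates below hold once
$S$ is sufficiently large in terms of all the other data. In particular
a factor that is independent of $S$, or polynomial in $S$, is at most
$e^S$. The implied constants still depend only on $d$.

\subsection{The auxiliary function}
Choose an integer $e$, and bases $u_1,\ldots,u_N\in R_e$ and
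$u'_1,\ldots,u'_N\in R'_e$ for the function fields of $X$ and $X'$ over
$\Q(\zeta)(j)$ and $\Q(\zeta)(j')$. We consider functions
\[ F=\sum_{k,l=1}^N\ \sum_{a=0}^{D-e}\ \sum_{b=0}^{D'-e}
     c_{klab}\,u_kj^a\,u'_lj'^b,\qquad c_{klab}\in\Z[\zeta]. \]
Let $\Delta=q\prod(1-q^m)^{24}$. At $(c_v,c'_v)$ there is an expansion
\begin{equation}\label{eq:exp}
 \Delta(q)^D\Delta(q')^{D'}F=\sum_{s,s'}A_v(s,s')\,q^sq'^{s'},
\end{equation}
where $s$ and $s'$ run over the non-negative multiples of $1/n$.

\begin{Lemma}\label{lem:siegel}
There is a non-zero $F$ such that all conjugates of the $c_{klab}$ have
absolute value at most $e^{O(S)}$, and $A_v(s,s')=0$ for all $v$
whenever $sy+s'y'<\Theta$.
\end{Lemma}
\begin{proof}
As $S\to\infty$ the number of unknowns is asymptotic to
$N^2S^2/(Hh')$. The number of equations is at most
\[ \frac Nn\Big(\frac{n\Theta}{y}+1\Big)\Big(\frac{n\Theta}{y'}+1\Big)
   \sim\frac{Nn^3S^2}{100Hh'}, \]
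which is less than half as large.

The coefficients of the equations lie in $\Z[\zeta]$. Each is the
product of the coefficient of $q^s$ in
\[ \Delta^Du_kj^a=(\Delta^eu_k)\,E_4^{3a}\Delta^{D-e-a} \]
and a similar coefficient for $X'$, where $s,s'\le2\Theta\ll nS$. On
the line where the imaginary part is $1/n$ we have
$|E_4|^3,|\Delta|\ll n^{12}$, and each conjugate of $\Delta^eu_k$ is
bounded independently of $S$. By Cauchy's inequality all conjugates of
the coefficients are at most $e^{O(S)}$. We now choose a $\Z$-basis for
$\Z[\zeta]$ and apply Siegel's lemma. The resulting function is
non-zero, since the products $u_kj^au'_lj'^b$ are linearly independent
over $\Q(\zeta)$.
\end{proof}

We fix such an $F$, and write $t(x)=t_x(F)$. The polar divisor of $F$
is at most $Dj^*(\infty)+D'j'^*(\infty)$. So Proposition~\ref{prop:zero}
applies to its divisor of zeros. By \eqref{eq:weights} and $N\le n^3$
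we obtain
\begin{equation}\label{eq:upper}
 \sum_{x\in\Sigma}w(x)\big(1+t(x)\big)\ll
 Nn^3\Big(L^{3/2}+\frac{n^2LH}{h'}\Big).
\end{equation}

\subsection{The product formula}
Let $x\in\Sigma$, and put $j_0=j(x)$ and $j'_0=j'(x)$. Then $j-j_0$ and
$j'-j'_0$ are local co-ordinates at $x$. We may therefore choose $i$
and $i'$ with $i/D+i'/D'=t(x)$ and
\[ \xi(x)=(\partial_i\partial'_{i'}F)(x)\ne0. \]
For each absolute value on $\Kbar$ we write
\[ J(x)=\max(1,|j_0|)^{D+i}\max(1,|j'_0|)^{D'+i'}. \]

\begin{Lemma}\label{lem:est}
If the absolute value is non-archimedean then $|\xi(x)|\le J(x)$. If it
is given by an embedding $\sigma:\Kbar\to\C$ then
\[ \log|\xi(x)|\le\log J(x)+O\big(S(1+t(x))\big). \]
If moreover $\sigma$ is an embedding over $K$, and $x\in\Sigma_\sigma$,
then we may subtract $\frac\pi4\kappa(x)\Theta$ from the right hand
side.
\end{Lemma}
\begin{proof}
Since $u_kj^a\in R_D$ and $u'_lj'^b\in R'_{D'}$, the first statement
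follows from Lemma~\ref{lem:der} and \eqref{eq:size}.

In the archimedean case, the disc in the $j$-plane with centre $j_0$
and radius $\varrho=\frac12\min(|j_0|,|j_0-1728|)$ contains no branch
point, and so lifts to $X(\C)$. Doing the same for $X'$ gives a bidisc
centred at $x$. By \eqref{eq:size}, on this bidisc
\begin{equation}\label{eq:sup}
 |F|\le e^{O(S)}\max(1,|j_0|)^D\max(1,|j'_0|)^{D'}.
\end{equation}
We have $|j_0(j_0-1728)|/\varrho\ll\max(1,|j_0|)$, and likewise for
$j_0'$. Also $(i+i')L\ll S\,t(x)$. The second statement now follows
from Cauchy's inequality.

Suppose that $x\in\Sigma_\sigma$, and let $\kappa$ and $v$ be as in
Lemma~\ref{lem:near}. It is enough to improve \eqref{eq:sup} by a
factor $e^{-\pi\kappa\Theta/4}$. Since $\kappa y\ge2$, we have
$|j|>10^5$ throughout the first disc. In this range $q$ is a
holomorphic function of $1/j$, with $|qj-1|<0.01$. So each point of the
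lifted disc has depth at least $\kappa y-\frac12$ at $c_v$, and there
$|\Delta|^{-1}\ll|j_0|$. The same holds for $X'$.

Cauchy's inequality at depth $1$ gives
$|A_v(s,s')|\le e^{O(S)+2\pi(s+s')}$. We also have
$\kappa y-\frac32\ge\kappa y/4$ and
$\kappa y'-\frac32\ge\kappa y'/4$. On the bidisc the series
\eqref{eq:exp} is therefore bounded by
\[ e^{O(S)}\sum_{sy+s'y'\ge\Theta}e^{-\pi\kappa(sy+s'y')/2}
   \le e^{O(S)-\pi\kappa\Theta/4}\sum_{s,s'}e^{-\pi(s+s')/2}. \]
The last sum converges and does not depend on $S$. Dividing by
$\Delta(q)^D\Delta(q')^{D'}$ gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Let $K'/K(\zeta)$ be a finite extension over which all the points of
$\Sigma$ are defined. We apply the product formula in $K'$ to each
$\xi(x)$, divide by $[K':\Q]$, and sum with the weights $w(x)$. By
\eqref{eq:heights}, the terms $\log J(x)$ for a given $x$ add up to
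\[ (D+i)h(j_0)+(D'+i')h(j'_0)\ll S(1+t(x)). \]
A proportion $1/d$ of the embeddings $K'\to\C$ are embeddings over $K$,
and we extend each of these to $\Kbar$. Lemmas~\ref{lem:est}
and~\ref{lem:near}(ii) then give
\[ \Theta Nn^2L^3\ll S\sum_{x\in\Sigma}w(x)\big(1+t(x)\big). \]
Comparing with \eqref{eq:upper}, we find
\[ \beta\ll L^{-3/2}+\frac{n^2H}{h'L^2}. \]
On the other hand Proposition~\ref{prop:gap} says that
$n^2H/h'\ll\beta^{-2}$. So $\beta\ll L^{-3/2}+\beta^{-2}L^{-2}$, and
hence $\beta\ll L^{-2/3}$. Since $H=h+L\le2hL$, we conclude that
\[ \lambda(E)\lambda(E')\asymp yy'=\beta^2Hh'\ll L^{-1/3}hh'.
   \qedhere \]
\end{proof}

\subsection{Curves over $\Q$}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
We have $\lambda(E)=h(E)$ and $\lambda(E')=h(E')$. Part (i) follows by
applying Theorem~\ref{thm:ineq} to the largest prime power dividing
$n$. For (ii) let $n=p$ be a large prime. By (i) the space
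$\mathcal H=\Hom_{\Qbar}(E,E')\otimes\Q$ is non-zero.

Suppose first that $E$ does not have complex multiplication. Then
Galois acts on $\mathcal H$ by a character $\chi$ with $\chi^2=1$, and
we must show that $\chi$ is trivial. Assume not. The quadratic twist
$E^\chi$ is isogenous to $E'$ over $\Q$, by an isogeny of degree at
most $163$ \cite{M}, \cite{K}. So there is an automorphism $\theta$ of
$E[p]$ with $\sigma\theta=\chi(\sigma)\theta\sigma$ for all $\sigma$ in
the Galois group. The module $E[p]$ is irreducible by \cite{M}, and so
absolutely irreducible since it is odd. Hence $\theta^2$ is a scalar,
whereas $\theta$ is not. Thus $\F_p[\theta]^\times$ is a Cartan
subgroup. It contains the image of $\ker\chi$, and is normalised by the
image of Galois.

By Bilu and Parent \cite{BP}, for $p$ larger than an effective absolute
constant such a Cartan subgroup is non-split. It then has no element
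with eigenvalues $1$ and $-1$, and so $\chi$ is odd. It follows that
$\rho(E^\chi)=\rho(E)^{-1}$. A real isogeny of degree $m$ changes
$\rho$ by a factor at most $m$. Therefore
\[ 1/163\le\rho(E)\rho(E')\le163. \]
By the hypothesis on signs, $\rho(E)$ and $\rho(E')$ are both at least
$1$ or both at most $1$. So $1/163\le\rho(E)\le163$, and the integer
$j(E)$ is bounded. The effective open image theorem of \cite{MW} now
shows that, for large $p$, the image of Galois contains $\SL_2(\F_p)$.
This is a contradiction.

Now suppose that $E$ has complex multiplication by an order in $M$.
Then $\mathcal H$ is a one-dimensional $M$-vector space, on which the
Galois group of $M$ acts by a character $\eta$ of order at most $6$. If
this group acts on $E[p]\otimes\overline{\F}_p$ by characters $\chi_1$
and $\chi_2$, then it acts on $E'[p]\otimes\overline{\F}_p$ by
$\chi_1\eta$ and $\chi_2\eta^{-1}$. If $\eta\ne1$ it follows that
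$\chi_2/\chi_1=\eta$. However for $p>163$ some twist of $E$ has good
reduction at $p$, and for that twist the ratio of the two characters
has order $p\pm1$ on inertia at $p$ \cite[Section 1.11]{Se}. Twisting
changes the ratio by a character of order at most $6$. So for large $p$
we have $\eta=1$. Then $\operatorname{Gal}(M/\Q)$ acts semilinearly on
$\mathcal H$, and by Hilbert's Theorem 90 it fixes a non-zero element.
\end{proof}

\begin{Remark}
In the proof of Theorem~\ref{thm:ineq} the hypothesis on signs is used
only in Lemma~\ref{lem:par}, but both Proposition~\ref{prop:gap} and
Lemma~\ref{lem:near} depend on that lemma. We do not know how to remove
the hypothesis. Nor does the method say anything about pairs for which
almost all the height of one curve comes from the denominator of its
$j$-invariant.
\end{Remark}

\end{document}
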